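# The critical exponent in the Harnack inequality for non-uniformly elliptic equations in non-divergence form

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $a_{ij}\partial_{ij}u=0$ with $\lambda(x)I\le (a_{ij})\le I$ and $\lambda^{-1}\in L^p$. Bowman proved a Harnack inequality for $p>\frac{d-1}{2}\big(d+2+\sqrt{d(d+4)}\big)$ and conjectured that it holds for $p>d-1$. We show that for $d\ge3$ the conjecture is false and the critical exponent is $d(d-1)$. The inequality holds for $p>d(d-1)$, and it fails for $p<d(d-1)$ even for smooth diagonal coefficients. We also find the optimal power of $\|\lambda^{-1}\|_{L^p}$ in the logarithm of the Harnack constant. In the plane, the inequality holds if and only if $p\ge1$.

## 1. Introduction

Let $d\ge2$ and $n=d-1$, and let $\lambda:B_2\to(0,1]$ be continuous, where $B_2\subset\mathbb R^d$. We study
$$a_{ij}\partial_{ij}u=0,\qquad \lambda(x)I\le A(x)=(a_{ij}(x))\le I. \tag{1.1}$$
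More generally, following [B], let
$$\mathcal P^-(X)=\lambda\operatorname{tr}X^+-\operatorname{tr}X^-,\qquad \mathcal P^+(X)=\operatorname{tr}X^+-\lambda\operatorname{tr}X^-.$$
A *supersolution* is a lower semicontinuous function with $\mathcal P^-(D^2u)\le0$ in the viscosity sense. A *subsolution* is an upper semicontinuous function with $\mathcal P^+(D^2u)\ge0$. A *solution* is both; classical solutions of (1.1) are examples. We seek estimates that depend on $\lambda$ only through
$$\Gamma_p=\Big(\frac1{|B_2|}\int_{B_2}\lambda^{-p}\Big)^{1/p}\ge1 .$$

### Previous results

For $p=\infty$ the Harnack inequality is the theorem of Krylov and Safonov [KS]. Armstrong and Smart [AS] proved decay of oscillation for $p\ge d$. To my knowledge, the best Harnack inequalities for finite $p$ are those of Bowman [B], who proved the following.

* The Harnack inequality holds for $p>p(d)=\frac{d-1}{2}\big(d+2+\sqrt{d(d+4)}\big)$. Here $p(2)\approx3.73$ and $p(3)\approx9.58$. The constant is $\exp(C\Gamma_p^{\nu})$ for any $\nu>dp^2/((p-n)^2-dpn)$.
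* For $p>d-1$, positive supersolutions satisfy an $L^q$ bound on $\log(u/\inf u)$ for $q<(p-n)/d$.
* For $d\ge3$ and $p<d-1$, both estimates fail.

He conjectured that the Harnack inequality holds for all $p>d-1$. He also showed that an earlier argument for $p>2d$ relied on a false estimate. Kim and Lee [KL] subsequently proved logarithmic Hessian estimates for bounded solutions when $p>d-1$, using a method of Mooney [M].

### New results

**Theorem 1.** *Let $u\ge0$ be a solution in $B_2$.*

*(a) If $d\ge3$ and $d(d-1)<p<\infty$, then*
$$\sup_{B_1}u\le\exp\big(C(d,p)\,\Gamma_p^{\,\nu}\big)\inf_{B_1}u,\qquad \nu=\frac{(d-1)p}{p-d(d-1)}.$$

*(b) If $d=2$, then $\sup_{B_1}u\le\exp(C\Gamma_1)\inf_{B_1}u$.*

**Theorem 2.** *(a) Let $d\ge3$, $0<p<\infty$ and $\varepsilon>0$. For arbitrarily large $M$ there is an equation (1.1) on $B_2$, with $A$ smooth and diagonal, and a smooth solution $u>0$, such that*
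$$\sup_{B_{1/5}}u\ge \tfrac1{10}e^{M}\inf_{B_{1/5}}u,\qquad \int_{B_2}(\lambda^{-p}-1)\le M^{\frac p{d-1}-d+\varepsilon}.$$

*(b) Let $d=2$, $0<p<1$ and $M\ge1$. There is an equation (1.1) on $B_2$ with smooth coefficients, and a smooth solution $u>0$, such that $\sup_{B_{1/5}}u\ge ce^M\inf_{B_{1/5}}u$, $\Gamma_1\le CM$ and $\Gamma_p\le2$. Here $c$ and $C$ are absolute constants.*

If $d\ge3$, $p<d(d-1)$ and $\varepsilon$ is small, then the Harnack ratio in Theorem 2(a) tends to infinity while $\Gamma_p\to1$. This disproves Bowman's conjecture in every dimension $d\ge3$. If $p>d(d-1)$, the same examples show that $\nu=p/(\frac pn-d)$ cannot be replaced by a smaller number. For $d=2$ the conjecture is true, and the Harnack inequality holds exactly when $p\ge1$. The only exponent left undecided is $p=d(d-1)$ for $d\ge3$.

We also improve the weak Harnack inequality of [B] and extend it to the endpoint $p=d-1$.

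**Theorem 3.** *Let $d\ge2$ and $d-1\le p<\infty$. Every supersolution $u>0$ in $B_2$ satisfies*
$$\int_{B_{3/2}}\Big(\log\frac{u}{\inf_{B_{3/2}}u}\Big)^{p/(d-1)}\le C(d,p)\,\Gamma_p^p .$$

Sections 2 and 3 prove the estimates. Sections 4 and 5 contain the counterexamples and are independent of them.

## 2. The weak Harnack inequality

Write $K=1/\lambda\ge1$. We use the following standard facts (see [CC, S, M]) and their counterparts for subsolutions.

* The inf-convolutions of a bounded supersolution are semiconcave and increase to it. Since $\lambda$ is continuous and positive, on any compact subset they are eventually supersolutions with $\lambda/2$ in place of $\lambda$. They then satisfy the differential inequality almost everywhere.
* Suppose a semiconcave function is touched from below, at each point of a compact set and on a fixed neighbourhood of that set, by functions with uniformly bounded Hessians. Then its gradient exists and is Lipschitz on that set, so the area formula applies.

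The next proof is based on Mooney's sliding argument [M], which was adapted to variable $\lambda$ in [KL]. We keep the vertices in a fixed convex set. This removes the need for a barrier or an upper bound on $u$.

**Lemma 4.** *If $u>0$ is a supersolution in $B_{4r}(x_0)$, then*
$$\int_{B_r(x_0)}\log\frac u{\inf_{B_r(x_0)}u}\le C(d)\int_{B_{4r}(x_0)}K^n .$$

*Proof.* Take $x_0=0$ and $r=1$. Since $K\ge1$, it suffices to show that a supersolution $u\ge0$ with $u\le1$ at some point of $B_1$ satisfies
$$\sum_{k\ge0}|B_1\cap\{u>5\cdot2^k\}|\le C\int_{B_4}K^n. \tag{2.1}$$
This estimate passes to increasing limits. After truncation and inf-convolution, we may therefore assume that $u$ is semiconcave near $\overline B_{7/2}$.

Let $V=\overline B_1$. For $y\in V$ and $k\ge0$, set
$$\alpha_k(y)=\min_{x\in\overline B_{7/2}}\big(u(x)+2^k|x-y|^2\big)\le5\cdot2^k .$$
Let $\mathcal C_k$ be the compact set of all minimizers as $y$ ranges over $V$. On $\mathcal C_k$ we have $u\le5\cdot2^k$ and $|x|\le1+\sqrt5<7/2$. The vertex belonging to $x\in\mathcal C_k$ is
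$$y_k(x)=x+2^{-k-1}\nabla u(x).$$
Almost everywhere on $\mathcal C_k$ we have $D^2u\ge-2^{k+1}I$. The supersolution inequality shows that the smallest eigenvalue of $D^2u$ is nonpositive and that the largest is at most $C2^kK$. Hence
$$0\le\det Dy_k\le CK^n\quad\text{a.e. on }\mathcal C_k. \tag{2.2}$$

A point $x\in B_{7/2}$ lies in $\mathcal C_k$ if and only if $u$ is differentiable at $x$, $y_k(x)\in V$, and
$$u(z)\ge u(x)+\nabla u(x)\cdot(z-x)-2^k|z-x|^2\quad\text{for all }z\in\overline B_{7/2}.$$
Since $V$ is convex, the set of $k$ for which these conditions hold is an interval. Thus the sets $\mathcal C_{k+1}\setminus\mathcal C_k$ are pairwise disjoint.

Fix $k$ and consider the convex function
$$f(x)=\max_{y\in V}\big(x\cdot y-\tfrac12|y|^2+2^{-k-1}\alpha_k(y)\big).$$
On $\overline B_{7/2}$ the expression in brackets is at most $\frac12|x|^2+2^{-k-1}u(x)$. Equality holds if $x\in\mathcal C_k$ and $y=y_k(x)$. Therefore $y_k(x)\in\partial f(x)$ for $x\in\mathcal C_k$. By monotonicity of $\partial f$, the map $R=(I+\partial f)^{-1}$ is single-valued and $1$-Lipschitz.

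Let $x\in V\setminus\mathcal C_k$. Choose $\xi\in V\cap\partial f(x)$ and put $y=(x+\xi)/2\in V$, so that $x=R(2y)$. There is $x'\in\mathcal C_{k+1}$ with $y_{k+1}(x')=y$. If $x'\in\mathcal C_k$, then
$$2y=x'+y_k(x')\in x'+\partial f(x'),$$
so $x'=R(2y)=x$, a contradiction. We have shown that
$$V\setminus\mathcal C_k\subset R\big(2\,y_{k+1}(\mathcal C_{k+1}\setminus\mathcal C_k)\big).$$
By (2.2) and the area formula,
$$|B_1\cap\{u>5\cdot2^k\}|\le|V\setminus\mathcal C_k|\le C\int_{\mathcal C_{k+1}\setminus\mathcal C_k}K^n .$$
Summing over $k$ gives (2.1). ∎

*Proof of Theorem 3.* Let $v=\log u$ and $R<2$. Cover $\overline B_R$ by finitely many open balls $B$, centred in $\overline B_R$, with $4B\subset B_2$. If two of them, $B$ and $B'$, intersect, then Lemma 4 gives
$$|B\cap B'|\,\big|\inf_Bv-\inf_{B'}v\big|\le C\int_{B_2}K^n.$$
By connectedness,
$$\int_{B_R}\big(v-\inf_{B_R}v\big)\le C(d,R)\,\Gamma_n^n. \tag{2.3}$$
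This proves the case $p=n$.

Now let $q=p/n>1$. We use the local Fefferman–Stein inequality ([FS]; see [GM, Chapter 6]). For a cube $Q_0$ and $v\in L^1(Q_0)$, it states that
$$\|v-v_{Q_0}\|_{L^q(Q_0)}\le C(d,q)\|v^\#\|_{L^q(Q_0)},\qquad v^\#(x)=\sup_{x\in Q\subset Q_0}\frac1{|Q|}\int_Q|v-v_Q|,$$
where $v_Q$ is the mean of $v$ over the cube $Q$.

Cover $B_{3/2}$ by finitely many cubes $Q_0\subset B_{7/4}$ of diameter $1/10$. Lemma 4, applied to the ball circumscribed about $Q$, bounds $v^\#$ by a constant times the Hardy–Littlewood maximal function of $K^n\mathbf 1_{B_2}$. Hence $\|v-v_{Q_0}\|_{L^q(Q_0)}\le C\Gamma_p^n$. By (2.3), we also have $0\le v_{Q_0}-\inf_{B_{7/4}}v\le C\Gamma_p^n$. Summing over the cubes finishes the proof. ∎

## 3. Proof of Theorem 1

The following lemma is a variant of Bowman's logarithmic local maximum principle [B, Proposition 1.4], and it is proved by his method.

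**Lemma 5.** *Let $s\ge1$, and let $u$ be a continuous subsolution near $\overline B_r(x_0)$. Suppose that $u(x_0)\ge e^s$ and that $u\le e^{2s}$ on $\overline B_r(x_0)$. Then*
$$r^d\le C(d)\,s^n\int_{B_r(x_0)\cap\{u>e^{s/2}\}}K^n .$$

*Proof.* Take $x_0=0$ and $r=1$, and let $F(z)=\exp(s/2+4s|z|^2)$. For $|y|\le1/4$, the function $u-F(\cdot-y)$ is at least $e^s-e^{3s/4}>0$ at the origin. On $\partial B_1$ it is at most $e^{2s}-e^{11s/4}<0$. Its maximum over $\overline B_1$ is therefore attained at a point $x\in B_1\cap\{u>e^{s/2}\}$. The margins are uniform, so the maximum points for sufficiently close sup-convolutions lie in the same set. We may thus assume that $u$ is semiconvex.

At a contact point, $y=x-(\nabla F)^{-1}(\nabla u(x))$. Put $H=D^2u(x)$ and $S=D^2F(x-y)$. Almost everywhere on the contact set we have $H\le S$, and the Jacobian of $x\mapsto y$ is
$$\det(I-S^{-1/2}HS^{-1/2}).$$
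Since $\mathcal P^+(H)\ge0$, the matrix $H$ is not negative definite, and $\|H^-\|\le CK\|S\|$. Also $\|S\|\,\|S^{-1}\|=1+8s|x-y|^2\le Cs$. So the nonnegative matrix $I-S^{-1/2}HS^{-1/2}$ has one eigenvalue at most $1$ and all eigenvalues at most $CKs$. The area formula gives the claim. ∎

By adding a small constant, we may assume $u>0$ in Theorem 1. Let $v=\log u$.

*Proof of (a).* Normalize $\inf_{B_{3/2}}u=1$, and put $\beta=p/n-d>0$. Theorem 3 and the inequalities of Chebyshev and Hölder give
$$s^n\int_{B_{3/2}\cap\{v>s/2\}}K^n\le Cs^n\,\Gamma_p^n\big(\Gamma_p^ps^{-p/n}\big)^{1-n/p}=C\Gamma_p^p\,s^{-\beta}.$$
Set $r(s)=(C'\Gamma_p^ps^{-\beta})^{1/d}$ with $C'$ large. By Lemma 5, if $v(x)\ge s\ge1$ and $\overline B_{r(s)}(x)\subset B_{3/2}$, then $v>2s$ somewhere in $\overline B_{r(s)}(x)$.

Take $s_0=C''\Gamma_p^{p/\beta}\ge1$, with $C''$ so large that $\sum_{j\ge0}r(2^js_0)<1/4$. If $v\ge s_0$ at a point of $B_1$, iteration produces points $x_j\in B_{5/4}$ with $v(x_j)\ge2^js_0$. This contradicts the continuity of $u$. Hence $\sup_{B_1}v\le s_0$, and $p/\beta=\nu$. ∎

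*Proof of (b).* We combine Lemma 4 with the maximum principle and planar topology, in the spirit of the classical planar arguments (see [Se]). Normalize $\inf_{B_{7/4}}u=1$.

Fix equally spaced points $x_j$ on $\partial B_{3/2}$, indexed cyclically. Take them so close together that the discs $B^j=B_{1/10}(x_j)$ satisfy $|B^j\cap B^{j+1}|\ge\frac12|B^j|$. By (2.3), there are points $z_j\in B^j$ with $v(z_j)\le C\Gamma_1$.

Let $S=\exp(C'\Gamma_1)$ with $C'>C$, and let $D_j$ be the component of $\{u<S\}\cap4B^j$ that contains $z_j$. Consider the function equal to $u$ on $D_j$ and to $S$ on $4B^j\setminus D_j$. It is continuous. It is also a supersolution in $4B^j$, since a test function touching it from below outside $D_j$ has a local maximum at the contact point. Lemma 4 gives
$$(C'-C)\,\Gamma_1\,|B^j\setminus D_j|\le C''\Gamma_1$$
with $C''$ absolute. For large $C'$ we obtain $|B^j\setminus D_j|<\frac14|B^j|$. Hence there are points $\xi_j\in D_j\cap D_{j+1}$.

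Join $\xi_{j-1}$ to $\xi_j$ by a path in $D_j$. This gives a closed curve in the annulus $\{1.1<|x|<1.9\}$ on which $u<S$. Since the discs $4B^j$ are convex, the curve is homotopic in the annulus to the polygon with vertices $x_j$. Thus $B_1$ lies in a bounded component of its complement. The maximum principle gives $u\le S$ in $B_1$. ∎

## 4. Raising a supersolution away from a grid

In this section $d\ge3$, and constants depend only on $d$. Subscripts on $w,\tilde w,g,\psi,E,W,\Phi$ denote partial derivatives, with no summation convention. For a smooth function $w$, put
$$\mu_w=\max_i(-w_{ii}).$$
Let $\kappa\ge1$ and $\ell>0$. We call $w$ **$(\kappa,\ell)$-admissible** on a set if, on that set,
$$\mu_w>0,\qquad w_{jj}\le\kappa\mu_w,\qquad|\nabla w_{jj}|\le\mu_w/\ell\qquad(1\le j\le d).$$
This property persists when $\kappa$ increases or $\ell$ decreases. If $w$ is admissible and $w_{ii}=-\mu_w$ at a point, then
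$$w_{ii}+\frac1{d\kappa}\sum_{j\ne i}w_{jj}<0 \tag{4.1}$$
there. So $w$ is a strict supersolution with ellipticity ratio $d\kappa$.

Write $\|t\|=\operatorname{dist}(t,\mathbb Z)$ and $\theta_*=1/(80d)$. For $\theta>0$ let
$$N_\theta=\{y\in\mathbb R^d:\ \|y_i\|\le10d\theta\text{ for all but at most one }i\}.$$
This is a neighbourhood of the edges of the cubic lattice, with density at most $C\theta^n$. Let $\omega=(\frac12,\dots,\frac12)$. Since $d\ge3$, any two sets of $d-1$ indices intersect. Hence
$$\operatorname{dist}(N_{\theta_*},\ \omega+N_{\theta_*})\ge\tfrac14. \tag{4.2}$$
This is the essential use of the assumption $d\geq 3$.

### A periodic profile

Let $0<\theta\le\theta_*$, $h\ge1$ and $a=h/\theta$. Fix an even function $\eta\in C_c^\infty(-1,1)$ that is nonincreasing on $[0,1)$ and has $\int\eta=1$. Let $\chi$ be the smooth, even, $1$-periodic function with
$$\chi(0)=0,\qquad\chi''(t)=\theta^{-1}\eta(\|t\|/\theta)-1 .$$
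On $[0,\frac12]$ the function $\chi'$ is concave and vanishes at both endpoints. It satisfies $0\le\chi'\le\frac12$ there, and it equals $\frac12-t$ for $t\ge\theta$. Consequently:

* $\chi$ is a nondecreasing function of $\|t\|$, and $0\le\chi\le\|t\|/2$;
* $\chi''=-1$ where $\|t\|\ge\theta$;
* $\chi\ge(10d-1)\theta/4\ge(d+4)\theta$ where $\|t\|\ge10d\theta$;
* $|\chi^{(k)}|\le C\theta^{1-k}$ for $k=1,2,3$.

Define
$$g(y)=(a+1)\sum_j\chi(y_j)-\frac1{2d}\log\sum_je^{2da\chi(y_j)} .$$

**Lemma 6.**

1. *$|D^kg|\le Ca^k$ for $k=1,2,3$.*
2. *We have $g\le da$ everywhere, $g\le dh$ where $\max_j\|y_j\|\le\theta$, and $g\ge(d+3)h$ outside $N_\theta$.*
3. *If $\|y_i\|=\max_j\|y_j\|\ge\theta$, then $g_{ii}+g_i^2\le-\frac12$.*

*Proof.* Put $s_j=\chi(y_j)$. The derivatives of $g$ of order $k$ in the variables $s_j$ are $O(a^k)$. Since $a\ge1/\theta$, the chain rule gives (1). Statement (2) follows from the bounds on $\chi$ and
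$$a\Big(\sum_js_j-\max_js_j\Big)-1\le g\le2a\sum_js_j .$$
For (3), let $\pi=e^{2das_i}/\sum_je^{2das_j}$, so that $\pi\ge1/d$, and let $\gamma=1+a(1-\pi)\geq 1$. Then
$$g_{ii}+g_i^2=\chi'(y_i)^2\big[\gamma^2-2da^2\pi(1-\pi)\big]+\chi''(y_i)\gamma .$$
The bracket is at most $2$, because $\gamma^2\le2+2a^2(1-\pi)$. The whole expression is therefore at most $\frac14\cdot2-1$. ∎

### The perturbation lemma

**Lemma 7.** *There are constants $C_0,P_0\ge1$, depending only on $d$, with the following property. Suppose that*
$$P\ge P_0,\qquad 0<\theta\le\theta_*,\qquad h\ge100\log P,\qquad \kappa/\theta\le P,\qquad h/\theta\le P .$$
*Let $U$ be an open subset of a cube of side $r$. Let $w$ be $(\kappa,r/P)$-admissible on $U$, with $\mu_w\ge\mu_0$ for a constant $\mu_0>0$. Given $z\in\mathbb R^d$, put*
$$U'=\{x\in U:\operatorname{dist}(x,\partial U)\ge r/P\},\qquad N=z+rP^{-4}N_\theta .$$
*Then there is $\phi\in C_c^\infty(U)$, $\phi\ge0$, such that $\tilde w=w+\phi$ has these properties.*

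*(i) On $U$, the function $\tilde w$ is $\big(C_0(\kappa/\theta+h^2/\theta^2),\,rP^{-20}\big)$-admissible, and $\mu_{\tilde w}\ge\mu_w/8$.*

*(ii) On $U'\setminus N$ we have $\phi\ge\frac12e^h\mu_0r^2$, and $\tilde w_{jj}\le C_0P\mu_w-\frac14e^h\mu_0$ for every $j$.*

*(iii) $\phi(z)\le\mu_0r^2$.*

*Proof.* After a translation and the scaling $w\mapsto r^{-2}w(r\,\cdot)$, we may assume that $r=1$ and $U\subset[0,1]^d$. Write
$$\mu=\mu_w,\qquad\rho=P^{-4},\qquad y=(x-z)/\rho,\qquad a=h/\theta\le P.$$
Choose cutoffs $\zeta,\xi\in C_c^\infty(U;[0,1])$ with $\xi=1$ on $U'$ and $\zeta=1$ near $\operatorname{supp}\xi$. We can arrange that $\operatorname{dist}(\operatorname{supp}\zeta,\partial U)\ge1/(2P)$ and that $|D^k\zeta|+|D^k\xi|\le CP^k$ for $k\le3$. The perturbation will be $\phi=\psi+\mu_0\zeta\Phi$.

*The first term.* This is a lamination, as in convex integration. It moves the positive part of $w_{ii}$ into the slabs $\{\|y_i\|\le\theta\}$.

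Admissibility gives $|\nabla\mu|\le P\mu$ almost everywhere. So on a ball $B_{1/(10P)}(x)\subset U$ we have $\mu\le e^{1/10}\mu(x)$, and the function $w_{ii}+\mu/2$ differs from its value at $x$ by at most $\mu(x)/4$. Let $b^i$ be the mollification of $(w_{ii}+\mu/2)_+$ at radius $1/(10P)$. Near $\operatorname{supp}\zeta$ we then have $b^i\ge0$ and
$$b^i\ge w_{ii}+\tfrac14\mu,\qquad b^i=0\ \text{ where }w_{ii}=-\mu,\qquad|D^kb^i|\le C\kappa P^k\mu\quad(0\le k\le3). \tag{4.3}$$
Set $\psi=\rho^2\zeta\sum_ib^i\chi(y_i)\ge0$. Differentiation gives
$$\psi_{jj}=\zeta b^j\chi''(y_j)+O(P^{-2}\mu),\qquad|D^3\psi|\le CP^7\mu . \tag{4.4}$$

*The second term.* Put
$$E=\exp\big(g(y)-(d+1)h-da(1-\xi)\big),\qquad W=e^h(d+1-|x|^2),\qquad\Phi=\frac{EW}{E+W}.$$
Note that $e^h\le W\le(d+1)e^h$. By Lemma 6(1), $|D^k\log E|\le C(a/\rho)^k\le CP^{5k}$ for $k=1,2,3$. Since $\log\Phi=-\log(e^{-\log E}+e^{-\log W})$, it follows that
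$$|D^k\Phi|\le CP^{5k}\Phi\qquad(k\le3). \tag{4.5}$$
Define
$$X=\frac{\Phi^2}{\rho^2E},\qquad Y=\frac{2e^h\Phi^2}{W^2}.$$
From $1/\Phi=1/E+1/W$ we get
$$c\,\Phi\le X+Y\le CP^8\Phi . \tag{4.6}$$
The function $(E,W)\mapsto EW/(E+W)$ is concave, so
$$\Phi_{jj}\le(\Phi/E)^2E_{jj}+(\Phi/W)^2W_{jj}.$$
Moreover $W_{jj}=-2e^h$ and $\rho^2E_{jj}/E=(g_{jj}+g_j^2)(y)+O(a^2P\rho)$, where $a^2P\rho\le1/P$. Lemma 6 therefore gives
$$\Phi_{jj}\le Ca^2X-Y\ \ \text{for all }j,\qquad \Phi_{ii}\le-\tfrac14X-Y\ \ \text{if }\|y_i\|=\max_j\|y_j\|\ge\theta. \tag{4.7}$$

*Estimates for $\tilde w$.* We claim that on $U$,
$$\mu_{\tilde w}\ge\tfrac18\big(\mu+\mu_0(X+Y)\big),\qquad \tilde w_{jj}\le C\frac\kappa\theta\mu+\mu_0(Ca^2X-Y)\quad\text{for all }j. \tag{4.8}$$

Suppose first that $\xi(x)=0$ or $\max_j\|y_j\|\le\theta$. By Lemma 6(2), $\Phi\le E\le e^{-h}\le P^{-100}$ at $x$. Hence $|D^2(\zeta\Phi)|+X+Y\le1/P$ there. Choose $i$ with $w_{ii}=-\mu$. Then $\zeta b^i=0$ at $x$, so (4.4) gives $\tilde w_{ii}\le-\mu/2$. This proves the first inequality in (4.8). The second follows from (4.3) and (4.4).

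In the remaining case, $\zeta=1$ near $x$, and we can choose $i$ with $\|y_i\|=\max_j\|y_j\|>\theta$. Then $\chi''(y_i)=-1$. By (4.3), (4.4) and (4.7),
$$\tilde w_{ii}=w_{ii}-b^i+O(P^{-2}\mu)+\mu_0\Phi_{ii}\le-\tfrac18\mu-\mu_0\big(\tfrac14X+Y\big).$$
The same three formulas give the upper bound for $\tilde w_{jj}$. This proves (4.8).

By (4.4), (4.5), (4.6) and (4.8),
$$|\nabla\tilde w_{jj}|\le CP^{15}(\mu+\mu_0\Phi)\le P^{20}\mu_{\tilde w}.$$
Together with (4.8), this proves (i).

On $U'\setminus N$ we have $E\ge e^{2h}\ge W$, so $W/2\le\Phi\le W$. Thus $\Phi\ge e^h/2$ and $Y\ge e^h/2$, while $Ca^2X\le CP^{10}\le e^h/4$. Now (ii) follows from (4.8).

Finally, if $z\in U$, then $\psi(z)=0$ and $\Phi(z)\le1$. This gives (iii). ∎

## 5. Proof of Theorem 2

For part (a), we build a supersolution $w^-$ that is of order $e^{-M}$ away from a thin tube, and a subsolution $-w^+$ that is of order $1$ at the origin. We then raise $w^+$ and $w^-$ until $-w^+$ is negative wherever $w^-$ is not very large. A solution can then be placed between them. Apart from a negligible error, the construction uses ellipticity ratio about $M^{1/n}$ on a set of measure about $M^{-d}$, which accounts for the exponent $nd$.

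### Step 0. Parameters and initial functions

Fix an integer $m\ge2$ with $2p/(n2^m-d)<\varepsilon$. Let $T$ be a large integer, and put
$$M=T^{\,n2^m-d},\qquad P=M^{\lceil4p\rceil+d+2}=T^J,\qquad L=P^{20},\qquad h=(\log T)^2 .$$
The integer $J$ does not depend on $T$, and $M\ge T^{2^m}\geq T^4$. From now on, constants $C,c$ may depend on $d,p,m$ but not on $T$, and all statements are for sufficiently large $T$. Note that $e^{ch}$ eventually exceeds every fixed power of $T$.

With $C_1=2C_0/\theta_*^2$, define
$$\theta_j=T^{-2^j},\qquad\kappa_j=C_1^{\,j}h^2T^{2^j}\quad(0\le j\le m),\qquad\bar\kappa=C_1^J\kappa_m .$$
Since $T^{2^m}=M^{1/n}T^{d/n}$ and $d/n\le3/2$,
$$\bar\kappa\le M^{1/n}T^2\le M. \tag{5.1}$$
The choice of $C_1$ also gives, for $j<m$ and $\kappa\ge h^2$,
$$C_0\Big(\frac{\kappa_j}{\theta_j}+\frac{h^2}{\theta_j^2}\Big)\le\kappa_{j+1},\qquad C_0\Big(\frac{\kappa}{\theta_*}+\frac{h^2}{\theta_*^2}\Big)\le C_1\kappa. \tag{5.2}$$

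Write $x=(x_1,x')$, and let $G(y)=e^{-|y|^2}-e^{-d}$ for $y\in\mathbb R^n$. Set
$$w_0^+=-e^{Mx_1}G(Mx'),\qquad w_0^-=e^{-M}(5-|x|^2),\qquad\mathcal B=[-2,2]\times[-d/M,d/M]^n .$$
We have $G>0$ if $|y|^2<d$. If $|y|^2\ge d$, then $\partial_{jj}G=(4y_j^2-2)e^{-|y|^2}>0$ for some $j$. By compactness,
$$\mu_{w_0^+}\ge cM^2e^{Mx_1}\quad\text{on }2\mathcal B.$$
Also $|D^kw_0^+|\le CM^ke^{Mx_1}$ for $k\le3$. Put $\ell_k=(MT)^{-1}L^{-k}$. Then on $2\mathcal B$ both functions $w_0^\pm$ are $(\kappa_0,\ell_0)$-admissible and satisfy $\mu_{w_0^\pm}\ge e^{-4M}$.

We will add finitely many nonnegative smooth functions to $w_0^\pm$. The current functions are always denoted by $w^\pm$.

### Step 1. The operation on a cube

Let $Q$ be a closed cube of side $\ell$. Let $w$ be $(\kappa,\ell)$-admissible on $Q$ with $\kappa\le\bar\kappa$, and let $\theta\in\{\theta_0,\dots,\theta_{m-1},\theta_*\}$. Admissibility gives $\min_Q\mu_w\ge e^{-\sqrt d}\max_Q\mu_w$.

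To *raise $w$ in $Q$ with width $\theta$* means to apply Lemma 7 with the above $P$ and $h$, and with
$$U=\operatorname{int}Q,\qquad r=\ell,\qquad\mu_0=\min_Q\mu_w.$$
The hypotheses hold because $\kappa,h,1/\theta\le M$ and $P\ge M^2$.

Divide $Q$ into $L^d$ closed cubes of side $\ell/L$, called its *children*. A child is *cleared* if it lies in $U'\setminus N$. By Lemma 7(ii), on a cleared child we have
$$\tilde w_{jj}\le-e^{h/2}\mu_w\ \text{ for all }j,\qquad\phi\ge e^{h/2}\ell^2\mu_w . \tag{5.3}$$
In particular, $\tilde w$ is $(1,\ell/L)$-admissible on a cleared child.

The proportion of children not contained in $U'$ is at most $C/P$. The children that meet $N$ lie in $z+\ell P^{-4}N_{2\theta}$, so their proportion is at most $C\theta^n$. Since $1/P\le\theta^n$,
$$\text{the proportion of children that are not cleared is at most }C\theta^n. \tag{5.4}$$

### Step 2. The iteration

We define *active* cubes of generations $k=0,\dots,M$. An active cube $Q$ of generation $k$ has side $\ell_k$ and carries a label $(\sigma,j,t)$. The label consists of a sign $\sigma\in\{+,-\}$, a level $j\in\{0,\dots,m\}$ and a counter $t\in\{0,\dots,J\}$. When $Q$ is created, it satisfies the following condition.

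> **(I)** On $Q$, the function $w^\sigma$ is $(\kappa_j,\ell_k)$-admissible, and both $w^+$ and $w^-$ are $(C_1^t\kappa_m,\ell_k)$-admissible.

Generation $0$ is the tiling of $\mathcal B$ by cubes of side $\ell_0$, all labelled $(+,0,0)$. The origin is a vertex of this tiling. For $k=0,\dots,M-1$, treat each active cube $Q$ of generation $k$ according to its label $(\sigma,j,t)$.

1. **If $j<m$,** raise $w^\sigma$ in $Q$ with width $\theta_j$, using $\kappa=\kappa_j$ and $z=0$. The children that are not cleared become active with label $(\sigma,j+1,t)$. If $k\ge m$, the cleared children become active with label $(\sigma,0,t)$. If $k<m$, the cleared children are *discarded*.

2. **If $j=m$ and $t<J$,** raise both functions in $Q$ with width $\theta_*$, using $\kappa=C_1^t\kappa_m$. Take $z=0$ for $w^+$ and $z=\ell_kP^{-4}\omega$ for $w^-$. By (4.2), no child meets both grids. Hence every child contained in $U'$ is cleared for some sign $\tau$, and it becomes active with label $(\tau,0,t+1)$. The other children are declared *bad*.

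3. **If $j=m$ and $t=J$,** declare $Q$ *bad* and do not subdivide it.

Lemma 7(i), (5.2) and (5.3) show that (I) is preserved. Each perturbation is compactly supported in the interior of its cube. So operations in different cubes of one generation do not interact, and $w^+(0)$ does not change.

At the end of the iteration,
$$w^\pm\text{ are }(\bar\kappa,\ell_M)\text{-admissible on }2\mathcal B,\qquad\mu_{w^\pm}\ge8^{-M}e^{-4M}\ge e^{-7M}\text{ on }2\mathcal B. \tag{5.5}$$
Let $\Omega$ be the union of the active cubes of generation $m$, and let $Z\subset\Omega$ be the union of the bad cubes. Active cubes of generation $k\le m$ have label $(+,k,0)$. Hence $w^-$ has been changed only in $\Omega$.

**Claim A.** *We have $|\Omega|\le M^{-d}$ and $|Z|\le CM/P$.*

Follow the nested cubes containing a uniformly random point of $\mathcal B$. Given an active cube of level $0$, (5.4) bounds the conditional probability of reaching level $m$ exactly $m$ generations later by
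$$\delta=\prod_{j<m}C\theta_j^n\le CT^{-n(2^m-1)}=\frac C{MT}.$$
Since $|\mathcal B|\le CM^{-n}$, we get $|\Omega|\le\delta|\mathcal B|\le M^{-d}$.

The probability of becoming bad under rule 2 is at most $CM/P$. To become bad under rule 3, the chain must visit level $m$ at $J+1$ different generations. Each visit ends a run through the levels $0,1,\dots,m$, and these runs are disjoint. Summing over the possible generations of the visits, we find that this has probability at most
$$(M\delta)^{J+1}\le CT^{-J-1}\le 1/P.$$
This proves Claim A.

**Claim B.** *We have $w^+>0$ on $\overline B_2\setminus\Omega$.*

On $\overline B_2\setminus\mathcal B$ we already have $w_0^+>0$. A point $x\in\mathcal B\setminus\Omega$ lies in a discarded child of a cube of some generation $k<m$. By (5.3) and Lemma 7(i), the function added to $w^+$ in that cube has value at $x$ at least
$$e^{h/2}\ell_k^2\,8^{-k}cM^2e^{Mx_1}\ge c\,e^{h/2}T^{-2}L^{-2m}e^{Mx_1}>e^{Mx_1}\ge-w_0^+(x).$$
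This proves Claim B.

**Claim C.** *At every $x\in\Omega\setminus Z$, we have $w^\sigma(x)-w_0^\sigma(x)\ge e^{3M}$ for some sign $\sigma$.*

Such a point lies in a nested chain of active cubes of generations $0,\dots,M$. Among any $m+1$ consecutive cubes of positive generation, one has level $0$ and was therefore cleared. So for some sign $\sigma$, at least $M/(4m+4)$ cubes of the chain were cleared for $w^\sigma$.

Each of these steps multiplies $\mu_{w^\sigma}(x)$ by at least $e^{h/2}$. Every other step multiplies it by at least $1/8$. By (5.3), the function added at the last of these clearings has value at $x$ at least
$$e^{-4M}\,8^{-M}\,\ell_M^2\,\exp\Big(\frac{hM}{8m+8}\Big)\ge\exp\Big(\frac{M(\log T)^2}{8m+8}-CM\log T\Big)\ge e^{3M}.$$
This proves Claim C.

### Step 3. The bad set

The set $Z$ is so small that we can afford a much larger ellipticity ratio near it. Let
$$U_*=Z+(-\ell_M,\ell_M)^d\subset2\mathcal B\subset[-4,4]^d.$$
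The bad cubes have disjoint interiors and side at least $\ell_M$. Hence $|U_*|\le3^d|Z|\le CM/P$.

Apply Lemma 7 to each of $w^\pm$ on $U_*$, with
$$r=8,\qquad\kappa=\bar\kappa,\qquad\theta=\theta_*,\qquad\mu_0=e^{-7M},$$
and with $P_*=8/\ell_M$ and $h_*=M^2$ in place of $P$ and $h$. The hypotheses follow from (5.5) and the bounds $M\le\log P_*\le CM\log T$. Take $z=0$ for $w^+$ and $z=8P_*^{-4}\omega$ for $w^-$.

We have $Z\subset U_*'$, and the two grids are disjoint by (4.2). By Lemma 7(ii), at each point of $Z$ one of the two functions increases by at least $e^{M^2-7M}\ge e^{3M}$. The conclusion of Claim C now holds on all of $\Omega$. Since $w_0^\pm\ge-e^{2M}$ on $\overline B_2$, the final functions satisfy
$$\max(w^+,w^-)>e^{2M}\quad\text{on }\Omega\cap\overline B_2. \tag{5.6}$$
By Lemma 7(iii),
$$w^+(0)\le-(1-e^{-d})+64e^{-7M}\le-\tfrac12. \tag{5.7}$$
By Lemma 7(i), the final functions are admissible with $\kappa=\kappa_*:=CM^4\geq\bar\kappa$ on $U_*$. They remain admissible with $\kappa=\bar\kappa$ on $2\mathcal B\setminus U_*$.

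### Step 4. The coefficients

Consider the compact sets
$$F^+=\overline B_2\cap\{w^+\le0\},\qquad F^-=\overline B_2\cap\{w^-\le e^{2M}\}.$$
By Claim B, $F^+\subset\Omega$. By (5.6), $F^+\cap F^-=\emptyset$.

Choose an open set $\Omega'$ with $\Omega\subset\Omega'\subset2\mathcal B$ and $|\Omega'|\le2M^{-d}$. Define
$$\lambda_0=\begin{cases}1/(d\kappa_*)&\text{on }U_*,\\ 1/(d\bar\kappa)&\text{on }\Omega'\setminus U_*,\\ 1&\text{elsewhere.}\end{cases}$$
For each $x\in\overline B_2$ there is a diagonal matrix $A$ such that
$$\lambda_0(x)I\le A\le I,\qquad\operatorname{tr}\big(AD^2w^\sigma(x)\big)<0\ \text{ if }x\in F^\sigma. \tag{5.8}$$
Indeed, $x$ belongs to at most one of $F^\pm$. If $x\in U_*\cup\Omega'$, use (4.1). Otherwise $x\notin F^+$ and $w^-=w_0^-$ near $x$, so $A=I$ works.

A matrix that satisfies (5.8) at $x$ also satisfies it near $x$. This is because $F^\pm$ are closed, $w^\pm$ are smooth, and $\lambda_0\le\lambda_0(x)$ near $x$. The conditions (5.8) are convex in $A$. A partition of unity therefore gives a smooth diagonal field $A(x)$ that satisfies them throughout $\overline B_2$.

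Let $\lambda(x)\ge\lambda_0(x)$ be the smallest diagonal entry of $A(x)$. By (5.1) and the choices of $P$ and $m$,
$$\int_{B_2}(\lambda^{-p}-1)\le CM^{-d}\bar\kappa^{\,p}+CM^{4p}\frac MP\le CM^{\frac pn-d}\,T^{2p}\le M^{\frac pn-d+\varepsilon}.$$

### Step 5. The solution

For fixed $T$, the operator $a_{ij}\partial_{ij}$ is uniformly elliptic with smooth coefficients. Hence there is $u\in C^\infty(B_2)\cap C(\overline B_2)$ with $a_{ij}\partial_{ij}u=0$ in $B_2$ and $u=\max(-w^+,0)$ on $\partial B_2$ [GT, Chapter 6]. The maximum principle gives $0\le u\le e^{2M}$.

On the open set $B_2\cap\{w^+<0\}$, the function $-w^+$ is a subsolution of this linear equation by (5.8). It is at most $u$ on the boundary of that set. Thus $u(0)\ge\frac12$ by (5.7), and $u>0$ in $B_2$ by the strong maximum principle.

On the open set $B_2\cap\{w^-<e^{2M}\}$, the function $w^-$ is a supersolution of the same equation. At boundary points of this set inside $B_2$, we have $w^-=e^{2M}\ge u$. Boundary points on $\partial B_2$ belong to $F^-$, hence not to $F^+$, so $u=0<w^-$ there. Thus $u\le w^-$ on this set.

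The point $x_*=e_2/10$ lies outside $2\mathcal B$, so $w^-(x_*)=w_0^-(x_*)\le5e^{-M}$. Therefore
$$\frac{u(0)}{u(x_*)}\ge\frac{e^M}{10}.$$
This proves Theorem 2(a). ∎

### The planar example

Let $d=2$ and $\rho=|x+3e_1|$, so that $1\le\rho\le5$ on $\overline B_2$. For $0<t\le1/20$, choose $\eta\in C_c^\infty(3-t,3+t)$ with $0\le\eta\le1/t$ and $\int\eta=1$. With $e_\rho=\nabla\rho$, put
$$\lambda=\frac1{1+M\rho\,\eta(\rho)},\qquad A=I-(1-\lambda)\,e_\rho\otimes e_\rho,\qquad u=\int_\rho^6\exp\Big(-M\int_0^s\eta\Big)\frac{ds}s .$$
Then $a_{ij}\partial_{ij}u=\lambda u''+u'/\rho=0$. We have $u(-e_1/10)\ge\log(2.95/2.9)$ and $u(e_1/10)\le e^{-M}$. Moreover, $\Gamma_1\le CM$ and
$$\int_{B_2}(\lambda^{-p}-1)\le CM^pt^{1-p}.$$
For $p<1$, the right side tends to $0$ as $t\to0$. This proves Theorem 2(b). ∎
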